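\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\newcommand{\nsub}{\refstepcounter{subsection}\paragraph{\thesubsection.}}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ga}{\Gamma}
\newcommand{\UU}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\EU}{\mathrm{EU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{K\"ahler groups which are linear only in positive characteristic}
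\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that certain special unitary groups over the ring $\FF_3[x^{\pm1},y^{\pm1}]$ are fundamental groups of smooth complex projective surfaces. These groups are infinite and residually finite, but all their complex linear representations have finite image. This answers a question of Brunebarbe, Klingler and Totaro.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Results}

\nsub
Call a group \emph{projective} if it is the fundamental group of a connected smooth complex projective variety. Projective groups are K\"ahler groups; see \cite{ABCKT} for the general theory. Much of what is known on Serre's problem of recognizing these groups comes from their linear representations in characteristic zero. Brunebarbe, Klingler and Totaro asked how much such representations can miss \cite[Remark 0.2 (5)]{BKT}. Does every infinite projective group have a complex linear representation with infinite image? Is this true at least when the group is residually finite? As possible counterexamples to the second statement they proposed the lattices $\SL(n,\mathcal O_S)$, where $\mathcal O_S$ is a ring of $S$-integers in a global field of positive characteristic.

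\nsub \label{setting}
We consider analogues of these lattices over a ring of dimension two. Let $C=\CC/\pi$ be an elliptic curve, let $x,y$ be a basis of $\pi\simeq\ZZ^2$, and put
\[
R=\FF_3[\pi]=\FF_3[x^{\pm1},y^{\pm1}],
\]
with the involution $\bar g=g^{-1}$ for $g\in\pi$. Let $C'\to C$ be a double cover branched along a set $E$ of $n$ points, with $n$ even. Let $P\to\CC$ be its pull-back to the universal cover of $C$. The group $\pi$ acts on $P$, and intersection numbers define a skew-hermitian form on the $R$-module $M=H_1(P,\FF_3)$:
\[
\pr{m}{m'}=\sum_{g\in\pi}(m\cdot gm')\,g .
\]
The module $M$ is free of rank $n$ and the form is nonsingular (Lemma \ref{module}). We write $\SU(M)\subset\SL(n,R)$ for the group of its isometries of determinant one.

\nsub
Klingler \cite{Kl} proved that an irreducible lattice of higher rank is never K\"ahler if the ambient group has a non-archimedean factor of characteristic zero. He left open the case of positive characteristic, which contains the candidates above. Recently Hu and Wu \cite{HW} constructed infinite projective groups with no non-trivial finite quotient. This settles the first question of \cite{BKT}, but says nothing about the second. We prove:

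\begin{theor}\label{main}
For every sufficiently large even integer $n$, the group $\SU(M)$ is the fundamental group of a smooth complex projective surface.
\end{theor}

\begin{theor}\label{reps}
For every sufficiently large even integer $n$, the group $\Ga=\SU(M)$ has the following properties.
\begin{itemize}
\item[\rm (a)] It is infinite and residually finite.
\item[\rm (b)] Every finite-dimensional representation of $\Ga$ over a field of characteristic different from $3$ has finite image.
\item[\rm (c)] It surjects onto a lattice of $\SL(n,\FF_3(\!(t)\!))$.
\end{itemize}
\end{theor}

So the second question of \cite{BKT} has a negative answer, even among linear groups. We know of no earlier K\"ahler group which is linear over some field without being linear over $\CC$.

\begin{rem}
We obtain $\Ga$ from the fundamental group of the complement of the dual variety of an elliptic normal curve, studied by Dolgachev and Libgober \cite{DL}, by killing powers of a few twists. The model for this is Assion's theorem \cite{As} (see also \cite{Wa}), which presents finite symplectic groups over $\FF_3$ as quotients of Artin's braid groups by the relation $\sigma^3=1$ and one relation on five strands. We do not use that theorem. The idea of producing projective groups by killing powers of twists appears in \cite{BK} and \cite{EF}. The last part of our proof follows the classical pattern for Steinberg groups: one shows that a kernel is central, as in \cite{vdK}, and then kills it with symbols.
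\end{rem}

\nsub
Here are two consequences for a surface $X$ with $\pi_1(X)\simeq\Ga$.

-- All complex local systems on $X$ have finite monodromy, yet $\pi_1(X)$ acts on a Bruhat--Tits building without a fixed point. Rigidity in characteristic zero therefore does not imply boundedness in positive characteristic.

-- There are local systems on $X$ in characteristic $3$ which are not subquotients of the reduction of any local system in characteristic zero, of any rank. Hence the theorems on representations in positive characteristic of \cite{BKT} and \cite{DY} apply to varieties about which complex representations give no information.

\nsub
Theorem \ref{main} does not decide whether lattices in positive characteristic can themselves be K\"ahler. By Theorem \ref{reps}, the finiteness of their complex representations cannot be the only reason why they should not be. The prime $3$ enters through the relations of Section \ref{monodromy}, and we do not treat other characteristics.

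\section{Reminder on unitary groups}

\nsub \label{heis}
In this section $A$ is a commutative noetherian $\FF_3$-algebra of Krull dimension at most $2$, with an involution whose ring of fixed elements is $A^+$. We let $M$ be any finitely generated projective $A$-module with a nonsingular skew-hermitian form, linear in the first variable. Its group of isometries is $\UU(M)$.

A \emph{hyperbolic pair} is a pair $p=(e,f)$ with $\pr ee=\pr ff=0$ and $\pr ef=1$. It spans a hyperbolic plane $\HH$, which we also denote by $p$. The \emph{Witt index} of $M$ is the largest number of mutually orthogonal hyperbolic pairs.

If $v$ belongs to a hyperbolic pair, let $\cN_v$ be the group of isometries which fix $v$ and act trivially on $v^\perp/Av$. Its elements are the maps
\[
E(v,w,\lambda):\ m\longmapsto m+\pr mv w+\pr mw v+\lambda\pr mv v,
\qquad w\in v^\perp,\quad \lambda-\bar\lambda=\pr ww .
\]
We call the class of $w$ in $v^\perp/Av$ the \emph{parameter} of this element. There is a central extension
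\[
1\longrightarrow A^+\longrightarrow\cN_v\longrightarrow v^\perp/Av\longrightarrow1 ,
\]
and the commutator of two elements with parameters $w,w'$ is $\pm(\pr w{w'}+\overline{\pr w{w'}})\in A^+$. Every element of $A^+$ has the form $\mu+\bar\mu$. Hence:
\begin{equation}\label{param}
\text{\emph{a subgroup of $\cN_v$ whose parameters include a hyperbolic plane contains $A^+$.}}
\end{equation}
If $v$ and $v'$ belong to orthogonal hyperbolic pairs then $E(v,\lambda v',0)=E(v',\bar\lambda v,0)$ for all $\lambda\in A$.

\nsub
Let $\cW(M)$ be the simplicial complex whose simplices are the sets of mutually orthogonal hyperbolic pairs. We use the following theorem, due to Mirzaii and van der Kallen \cite{MK} for hyperbolic modules and to Friedrich \cite{Fr} in the form needed here. Their bounds depend only on the unitary stable rank of $A$, which is bounded in terms of the dimension. (They work with ordered sequences of pairs; $\cW(M)$ is a retract of the resulting space.)

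\begin{theor}\label{stability}
There is an integer $g_0\geq2$ such that, for all $A$ and $M$ as above with $M$ of Witt index at least $g_0$:
\begin{itemize}
\item[\rm (a)] $\cW(M)$ is connected and simply connected;
\item[\rm (b)] the inclusion $\UU(M)\subset\UU(M\oplus\HH)$ induces an isomorphism on $H_1(-,\ZZ)$, and the inclusion of the commutator subgroups induces an isomorphism on $H_2(-,\ZZ)$.
\end{itemize}
\end{theor}

\begin{cor}\label{transitive}
Suppose that $M$ has Witt index at least $g_0$. The group $\EU(M)$ generated by $\cN_e$ and $\cN_f$ does not depend on the hyperbolic pair $(e,f)$. It is normal in $\UU(M)$ and transitive on hyperbolic pairs.
\end{cor}

\begin{proof}
Let $q$ be a hyperbolic pair orthogonal to $p=(e,f)$. The groups $\cN_e$ and $\cN_f$ contain two opposite unipotent radicals of the group $\mathrm{Sp}(4,\FF_3)$ acting on $p\oplus q$, and these generate it. So the group defined by $p$ contains an element carrying $p$ to $q$, and it therefore equals the group defined by $q$. Conclude by the connectedness of $\cW(M)$.
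\end{proof}

\nsub
Now let $A=\FF_3[\pi]$, where $\pi$ is $\ZZ$ or $\ZZ^2$. Given mutually orthogonal hyperbolic pairs $p_1,p_2,p_3$ and $g\in\pi$, let $\delta_i(g)$ be the isometry which is multiplication by $g$ on $p_i$ and the identity on $p_i^\perp$.

\begin{prop}\label{K2}
Let $M=M_0\oplus\HH^k$, with $M_0$ free of rank $2$ and $k$ large. Then $\EU(M)=\SU(M)$. If $\pi=\ZZ^2$ has basis $x,y$, then $H_2(\SU(M),\ZZ)$ is generated by the class of the torus defined by the commuting elements
\[
h_x=\delta_1(x)\delta_2(x)^{-1},\qquad h_y=\delta_1(y)\delta_3(y)^{-1}.
\]
\end{prop}

\begin{proof}
Let $\GW(A)$ be the Grothendieck--Witt spectrum of skew-hermitian forms over $A$. Its homotopy groups in positive degrees are those of $B\UU_\infty^+$, where $\UU_\infty=\bigcup_j\UU(M\oplus\HH^j)$. By Theorem \ref{stability}\,(b), $\GW_1(A)$ is the abelianization of $\UU(M)$, and $\GW_2(A)$ is the second homology group of its commutator subgroup.

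There is a natural fibre sequence $K(A)_{hC_2}\to\GW(A)\to L(A)$ \cite[Theorem 7.6]{Sch}. The assembly maps $B\pi_+\wedge K(\FF_3)\to K(A)$ and $B\pi_+\wedge L(\FF_3)\to L(A)$ are equivalences, by the fundamental theorems for Laurent extensions \cite{Qu,Ra}. No decoration intervenes, as the rings involved are regular. So $B\pi_+\wedge\GW(\FF_3)\to\GW(A)$ is an equivalence too.

The groups $\GW_i(\FF_3)$, $i=-1,0,1,2$, are $0,\ZZ,0,0$. Indeed the first is an odd $L$-group of a field, the second is generated by $\HH$, and the last two are $H_1$ and $H_2$ of the stable symplectic group over $\FF_3$. Therefore
\[
\GW_1(A)\simeq H_1(\pi,\ZZ),\qquad \GW_2(A)\simeq H_2(\pi,\ZZ),
\]
and both isomorphisms come from the map $\phi:B\pi\to B\UU_\infty^+$ induced by $\delta_1$. Since $\det\delta_1(g)=g^2$, the commutator subgroup of $\UU(M)$ is $\SU(M)$.

Let $\pi=\ZZ^2$. The generator of $\GW_2(A)$ is the class of $\phi$ on the top cell of the torus $B\pi$. It is represented by $\phi-\phi_x-\phi_y$, where $\phi_x,\phi_y$ are the composites of $\phi$ with the projections onto the two coordinate circles. Addition in $B\UU_\infty^+$ is induced by block sum, so this map is induced by $x\mapsto h_x$, $y\mapsto h_y$. (This is Loday's description of Steinberg symbols \cite{Lo}.)

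Clearly $\EU(M)\subset\SU(M)$, so it remains to see that $\UU(M)/\EU(M)$ is abelian. Put $W=M_0\oplus\HH^{g_0}$. Repeated use of Corollary \ref{transitive} gives $\UU(M)=\EU(M)\,\UU(W)$. The sum of $W$ and its opposite is hyperbolic, so for large $k$ the module $W^\perp$ contains a copy $W'$ of $W$. An isometry of $M$ exchanges $W$ and $W'$, hence also $\UU(M)=\EU(M)\,\UU(W')$. The groups $\UU(W)$ and $\UU(W')$ commute, which proves the claim.
\end{proof}

\section{Proof of Theorem \ref{main}}

We return to the notation of Section \ref{setting}, with $n$ even and large. Let $\iota$ be the involution of the double covers $C'$ and $P$. It acts on $M$ by $-1$.

\nsub \label{monodromy}
A \emph{$k$-disc} is a closed disc in $C$ containing exactly $k$ points of $E$, all in its interior. An \emph{arc} is an embedded arc joining two points of $E$ and avoiding the others. The preimage of an arc in $P$ is a union of circles, permuted simply transitively by $\pi$. Disjoint arcs give orthogonal isotropic vectors of $M$. Two arcs which meet only in one common endpoint give a hyperbolic pair, for a suitable choice of oriented circles.

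\begin{lem}\label{module}
The form on $M$ is nonsingular, and $M=M_0\oplus\HH^{(n-2)/2}$ with $M_0$ free of rank $2$.
\end{lem}

\begin{proof}
We have $M=H_1(C\smallsetminus E,\mathcal R)$, where $\mathcal R$ is a rank one local system of $R$-modules with monodromy $-1$ around each point of $E$. As $2$ is invertible, $\mathcal R$ has no homology on small circles around these points. The surface $C\smallsetminus E$ retracts onto a wedge of $n+1$ circles, one of which surrounds a point of $E$. So the homology is concentrated in degree $1$, where it is free of rank $n$, and Poincar\'e duality shows that the form is nonsingular. A chain of $n-2$ arcs in an $(n-1)$-disc has a nondegenerate alternating Gram matrix with entries in $\FF_3$. It spans a copy of $\HH^{(n-2)/2}$, whose orthogonal complement is projective, hence free \cite{Sw}.
\end{proof}

An element of the braid group $B_n(C)$ is given by an isotopy from the identity of $C$ to a homeomorphism preserving $E$. Let $\widehat B$ be the group of braids whose final homeomorphism lifts to $C'$, each equipped with one of its two lifts. The isotopy determines a lift to $\CC$. So $\widehat B$ acts on $P$, up to isotopy and commuting with $\pi$, and we obtain
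\[
\rho:\widehat B\longrightarrow\UU(M).
\]
A braid supported in a disc has a canonical lift, which is the identity outside the disc. In this way we view in $\widehat B$ the half twist $\sigma_D$ of a $2$-disc $D$ and the full twist $T_\Delta$ of a $k$-disc $\Delta$. Let $G$ be the quotient of $\widehat B$ by all the relations
\begin{equation}\label{relations}
\sigma_D^3=1,\qquad T_\Delta^3=1\quad(k=4),\qquad T_\Delta^2=1\quad(k=3,5).
\end{equation}

These relations hold in $\UU(M)$, by the Picard--Lefschetz formula. Indeed $\rho(\sigma_D)$ is $m\mapsto m\pm\pr mv v$, where $v$ is a circle above the arc in $D$. For $k=4$, $\rho(T_\Delta)$ is $m\mapsto m\pm2\pr mc c$, with the same sign, where $c$ is a lift of $\partial\Delta$. For odd $k$, $T_\Delta^2$ lifts to Dehn twists along null-homologous curves. Thus $\rho$ factors through $G$.

Let $\widehat K$ be the kernel of the natural map $\widehat B\to H_1(C,\ZZ)$, and let $G_0$ be its image in $G$. The elements in \eqref{relations} lie in $\widehat K$ and form a set invariant under conjugation. So $G_0$ is the quotient of $\widehat K$ by these same relations. The main point is:

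\begin{prop}\label{presentation}
The homomorphism $\rho$ maps $G_0$ isomorphically onto $\SU(M)$.
\end{prop}

\nsub \label{geometry}
We first deduce Theorem \ref{main} from Proposition \ref{presentation}. Let $U$ be a smooth connected quasi-projective variety. A \emph{boundary loop} of $U$ is the image of a small circle around $0$ under a holomorphic map from the punctured disc to $U$ which is meromorphic at $0$. The next lemma is a form of a well-known fact about projective orbifolds.

\begin{lem}\label{orbifold}
Let $\pi_1(U)\to\Ga$ be a surjection. Suppose that every boundary loop has finite order in $\Ga$, and that the kernel is normally generated by finitely many boundary loops. Then $\Ga$ is the fundamental group of a smooth projective surface.
\end{lem}

\begin{proof}
Choose a smooth projective compactification of $U$ whose boundary $\bigcup D_j$ has simple normal crossings. After blowing up boundary strata, each of the finitely many given discs meets the boundary at a smooth point. Its loop is then conjugate to a power of a meridian $\mu_j$ of some $D_j$. Let $n_j$ be the order of $\mu_j$ in $\Ga$. Then $\Ga$ is the quotient of $\pi_1(U)$ by the $\mu_j^{n_j}$. This is the fundamental group of the smooth stack $\mathcal X$ obtained by taking the $n_j$-th root of $D_j$ for all $j$.

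Let $L_j$ be the tautological root of $\mathcal O(D_j)$ on $\mathcal X$. The projective bundle of $\mathcal O^{\oplus3}\oplus\bigoplus_jL_j^{\oplus3}$ also has fundamental group $\Ga$, and its stabilizers are trivial outside a closed subset of codimension at least $3$. Its coarse space is projective. A general complete intersection surface in the coarse space misses that subset and is smooth. It has fundamental group $\Ga$ by the Lefschetz theorem for quasi-projective varieties \cite[Part II, 1.2]{GM}.
\end{proof}

Write $C'$ as $\{w^2=s\}$, with $s\in H^0(C,L^2)$ and $\deg L=n/2$. Let $U\subset H^0(C,L^2)$ be the set of sections with simple zeros. The space of $n$-point subsets of $C$ maps to $\mathrm{Pic}^n(C)$. This map is a locally trivial fibration, because translations act transitively on the base. Its fibre is $U/\CC^*$, so
\[
\pi_1(U/\CC^*)=\ker\bigl(B_n(C)\to H_1(C,\ZZ)\bigr).
\]
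The family of double covers over $U$ defines a homomorphism $\pi_1(U)\to\widehat K$. It sends the loop $z:\theta\mapsto e^{i\theta}s$ to $\iota$. Hence
\[
\pi_1(U)/\langle z^2\rangle\simeq\widehat K .
\]

The group $\pi_1(U)$ is generated by the meridians of the discriminant hypersurface, which is irreducible. So $G_0$ is generated by half twists, and these are conjugate. In the abelianization of $G_0$ the relations \eqref{relations} give $\sigma_D^3=1$ and, for $k=5$, $\sigma_D^{40}=1$. Thus \emph{$G_0$ is perfect}.

\begin{proof}[Proof of Theorem \ref{main}]
For given $k\leq5$, any two $k$-discs are related by a braid. We can make its homology class zero by moving a point outside the disc. So the relations \eqref{relations} form four conjugacy classes in $\widehat K$. Each is represented by a boundary loop of $U$: let $k$ zeros of the section collide at the appropriate speed, the others remaining distinct. The element $z^2$ is also a boundary loop. By Proposition \ref{presentation}, these five loops normally generate the kernel of a surjection $\pi_1(U)\to\SU(M)$.

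An arbitrary boundary loop comes from a family $t^as_t$, with $a\in\ZZ$, $s_t$ holomorphic and $s_0\neq0$. It is the product of $z^a$ and a braid supported in disjoint small discs around the zeros of $s_0$. The braid groups of these discs act on $M$ through the group generated by maps $m\mapsto m\pm\pr m{c_i}c_i$, for finitely many vectors $c_i$ with $\pr{c_i}{c_j}\in\FF_3$. This group is finite, since its elements have the form $m\mapsto m+\sum a_{ij}\pr m{c_i}c_j$ with $a_{ij}\in\FF_3$. So Lemma \ref{orbifold} applies.
\end{proof}

\nsub \label{pushing}
We now start the proof of Proposition \ref{presentation}. The first task is to find the groups $\cN_v$ inside $G$. We use standard facts on point pushing, for which see \cite[Chapter 4]{FM}, and the following observation.

\begin{lem}\label{discs}
In $C$, or in the complement of a fixed $2$-disc, any two $3$-discs are joined up to isotopy by a sequence of $3$-discs in which consecutive terms are disjoint.
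\end{lem}

\begin{proof}
Place the points on a segment and let $\Delta$ contain the first three. The braid group is transitive on $3$-discs. It is generated by the half twists of consecutive points and by two motions of the first point around the torus. Each generator $\beta$ is supported away from some $3$-disc disjoint from $\Delta$, and that disc is then disjoint from $\beta\Delta$ too. Use induction on word length.
\end{proof}

Fix a $2$-disc $D$ with centre $*$, and a circle $v$ above its arc. Put $E'=E\smallsetminus D$ and $F=\pi_1(C\smallsetminus E',*)$. Let $C''\to C$ be the double cover branched along $E'$ which agrees with $C'$ outside $D$. Let $P'$ be its pull-back to $\CC$, and let
\[
\psi:F\longrightarrow\pi\times\{\pm1\}
\]
be the monodromy of $P'\to C$. The surface $P'$ is obtained from $P$ by replacing each tube above $D$ with two discs. Therefore
\[
H_1(P',\FF_3)=v^\perp/Rv .
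\]

Move $D$ along a loop in $C\smallsetminus E'$, allowing it to rotate. Since $C''$ does not change, this braid has a lift which is the identity away from the track of $D$. Let $H_D\subset G$ be the group of these lifts. The element $\sigma_D$ is central in $H_D$, and $\bar F=H_D/\langle\sigma_D\rangle$ is a quotient of $F$.

A motion along $\gamma$ acts trivially on $H_1(P',\FF_3)$. It multiplies $v$ by $\psi(\gamma)$, viewed in $\pm\pi\subset R^\times$. So $\psi$ is defined on $H_D$ and on $\bar F$; let $N_D$ and $\bar N$ be its kernels there. Then $\rho(N_D)\subset\cN_v$. If $\psi(\gamma)=1$, the two feet of a tube travel along closed loops $\tilde\gamma$ and $\iota\tilde\gamma$ in $P'$. A cycle running through the tube is changed by the difference of these loops. Hence, up to a sign independent of $\gamma$,
\begin{equation}\label{feet}
\text{the motion along $\gamma$ has parameter }2[\tilde\gamma]\in H_1(P',\FF_3).
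\end{equation}

\begin{prop}\label{heisenberg}
The homomorphism $\rho$ is injective on $H_D$, and $\rho(N_D)=\cN_v$.
\end{prop}

\begin{proof}
The equality follows from \eqref{feet} and \eqref{param}. The group $\langle\sigma_D\rangle$ maps isomorphically onto $\FF_3\subset R^+$. So it suffices to prove that $\bar N\to\cN_v/\FF_3$ is injective.

In this proof the discs $\Delta$ are disjoint from $D$. We write $F_\Delta$ for the fundamental group at $*$ of $C\smallsetminus E'$ with the interior of $\Delta$ removed. A \emph{tail} of $\Delta$ is a path in that surface from $*$ to $\partial\Delta$.

\medskip\noindent\emph{Step 1: loops inside a disc.}
Consider a simple loop at $*$ which bounds a disc containing $k$ points of $E'$. Up to a power of $\sigma_D$, the motion along it is the quotient of the commuting full twists of a $(k+2)$-disc and a $k$-disc. By \eqref{relations}, this loop has order dividing $2,3,2$ in $\bar F$ for $k=1,2,3$ respectively.

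Let $\Delta$ be a $k$-disc with a tail and with a chain of arcs $b_1,\dots,b_{k-1}$. Let $u_1,\dots,u_k\in\bar F$ be the corresponding standard meridians. We have just seen that
\[
u_i^2=(u_iu_j)^3=(u_iu_ju_l)^2=1\qquad(i<j<l).
\]
It follows that $u_iu_ju_l=u_lu_ju_i$ for all $i,j,l$, so the products $u_iu_j$ commute. We get a homomorphism
\[
V:\bigoplus_i\FF_3b_i\longrightarrow\bar N,\qquad V(b_i)=u_iu_{i+1}.
\]
Note that $V(b_i+\dots+b_j)=u_iu_{j+1}$ is again the loop around an arc.

\medskip\noindent\emph{Step 2: changing the tail.}
Let $\Delta$ be a $2$-disc and $r$ its boundary loop, based by a tail $\alpha$. We claim that in $\bar F$
\begin{equation}\label{transparent}
frf^{-1}=r^{\varepsilon}\qquad\text{for all }f\in F_\Delta\text{ with }\psi(f)=(1,\varepsilon).
\end{equation}
The claim is invariant under conjugation by $F_\Delta$, so we may take $\alpha$ embedded. Let $e\in E'\smallsetminus\Delta$, and let $u$ be a meridian of $e$ whose tail is embedded and disjoint from $\alpha$. By Step 1 we have $u^2=(ru)^2=1$, so $u$ inverts $r$. Let $F'$ be the quotient of $F_\Delta$ by these two relations, for all such choices of tails. It maps to $\bar F$.

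Let $\mathcal P$ be the group of mapping classes obtained by dragging $e$ along loops which avoid $*$, $\Delta$ and the other points of $E'$. It acts on $F'$. It is generated by the draggings along loops disjoint from $\alpha$, which fix $r$, and by dragging $e$ around $*$ along the tail of $u$, which conjugates $r$ by $u^{\pm1}$. Thus $\mathcal P$ preserves the subset $\{r,r^{-1}\}$ of $F'$. So every element of the $\mathcal P$-orbit of $u$ inverts $r$.

This orbit contains all conjugates of $u$ in $F_\Delta$. Indeed, dragging $*$ along a loop induces conjugation by that loop. Dragging $*$ along the same loop together with $e$ and the tail of $u$ fixes $u$. The two mapping classes agree once $e$ is forgotten, so they differ by an element of $\mathcal P$.

Now let $F_\Delta$ act by conjugation on the set of $F_\Delta$-conjugates of $r^{\pm1}$ in $\bar F$. We have shown that every meridian of a point outside $\Delta$ acts by inversion, which commutes with the whole action. As $(ru)^2=r^3=1$, the element $r$ acts trivially. The quotient of $F_\Delta$ in which $r=1$ and these meridians become one central involution is $\pi\times\{\pm1\}$, because $n$ is even. This proves \eqref{transparent}.

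We draw two consequences. First,
\begin{equation}\label{commute}
\text{\emph{the loops around two equal or disjoint arcs commute, whatever their tails.}}
\end{equation}
Indeed, by \eqref{transparent} the tail of the second loop can be made to avoid the first arc without changing the element of $\bar F$. Then \eqref{transparent} applies to the first loop.

Second, let $\Delta$ be a $k$-disc with $k\leq7$, and let $V$ be as in Step 1. For $g\in\pi$ put $V_g=fVf^{-1}$, where $f\in F_\Delta$ satisfies $\psi(f)=(g,1)$. By \eqref{transparent} this does not depend on $f$. Moreover an element $f\in F_\Delta$ with $\psi(f)=(l,\varepsilon)$ conjugates $V_g(w)$ into $V_{lg}(\varepsilon w)$.

\medskip\noindent\emph{Step 3: commutators.}
Let $\Delta$ be a $3$-disc, with a tail and a chain $b_1,b_2$. Put
\[
c(g,h)=[V_g(b_1),V_h(b_2)],\qquad\text{where }[a,b]=aba^{-1}b^{-1}.
\]
Let $\Delta'$ be a $3$-disc disjoint from $\Delta$. Extend $b_1,b_2$ to a chain $b_1,\dots,b_6$ in a $7$-disc, ending with a given chain in $\Delta'$. The arc defined by $b_1+b_2+b_3$ is disjoint from $b_2$. So by \eqref{commute}, $V_g(b_1+b_3)$ commutes with $V_h(b_2)$. In the same way $V_h(b_2+b_4)$ commutes with $V_g(b_3)$. Therefore
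\[
[V_g(b_1),V_h(b_2)]=[V_g(-b_3),V_h(b_2)]=[V_g(-b_3),V_h(-b_4)].
\]
Repeating this computation, with either choice of signs, we get
\begin{equation}\label{slide}
[V_g(\varepsilon b_1),V_h(\varepsilon b_2)]=[V_g(\varepsilon b_5),V_h(\varepsilon b_6)]\qquad(\varepsilon=\pm1).
\end{equation}

The group $F$ is generated by $F_\Delta$ and by $u_1,u_2,u_3$, and these three meridians lie in $F_{\Delta'}$. By Step 2 and \eqref{slide}, all of $F$ permutes these commutators through the action of $\psi(F)$ on the indices $(g,h,\varepsilon)$. So they are central in $\bar N$, and they generate a normal subgroup $Z$ of $\bar F$. By \eqref{slide} and Lemma \ref{discs}, $Z$ does not depend on $\Delta$ or on the chain.

Being central, the commutators are bilinear. So they do not depend on $\varepsilon$, and $c(g,h)^3=1$. We have $c(g,g)=1$ by Step 1. We have $c(g,h)=c(h,g)$, because $V_g(b_1+b_2)$ and $V_h(b_1+b_2)$ commute. Finally, the arc $b_4$ can be chosen in any homotopy class of paths in $C$, as one sees by dragging $\Delta'$ around the torus. This translates both indices on the right of \eqref{slide} by an arbitrary element of $\pi$. Hence $c(g,h)$ depends only on $gh^{-1}$.

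Thus $Z$ is an elementary abelian $3$-group generated by the $c(g,1)=c(g^{-1},1)$ with $g\neq1$. By \eqref{feet}, $\rho$ sends $c(g,1)$ to $\pm(g+g^{-1})$. These elements form a basis of $R^+/\FF_3$, so $Z$ injects into $R^+/\FF_3$.

\medskip\noindent\emph{Step 4: conclusion.}
The group $\bar N$ is generated by the loops around arcs, with all possible tails. Indeed, modulo these loops, two meridians of distinct points with disjoint tails are equal. So the standard meridians all become equal. They also become central, as one sees by dragging one point around the torus. The quotient is therefore $\pi\times\{\pm1\}$.

A loop around an arc is $V_1(b_1)$ for some $3$-disc as in Step 3. The group $F$ is generated by the loops avoiding the arc $b_1$ and by $u_2=V_1(b_2)u_3$. Modulo $Z$, the element $V_1(b_2)$ commutes with every $V_g(b_1)$, while $u_3$ avoids $b_1$. By Step 2, $F$ acts on the elements $V_g(\pm b_1)$ of $\bar N/Z$ through $\psi$. So they are central in $\bar N/Z$.

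Hence $\bar N/Z$ is an elementary abelian $3$-group. As meridians have square $1$ in $\bar F$, the group $\bar N$ is a quotient of $\pi_1(P')$. So $\bar N/Z$ is a quotient of $H_1(P',\FF_3)$, and by \eqref{feet} the parameter map is injective on it. Together with Step 3, this proves the proposition.
\end{proof}

\begin{cor}\label{twodiscs}
Let $D,D'$ be disjoint $2$-discs, with circles $v,v'$.
\begin{itemize}
\item[\rm (a)] Every element of $H_{D'}$ which fixes $v$ normalizes $H_D$ and $N_D$.
\item[\rm (b)] For every $\lambda\in R$, some element of $N_D\cap N_{D'}$ maps to $E(v,\lambda v',0)$.
\end{itemize}
\end{cor}

\begin{proof}
(a) The motions of $D'$ which avoid $D$ fix $v$ and normalize both groups. They realize every value of the homomorphism $\psi$ attached to $D'$. By \eqref{feet}, those in $N_{D'}$ realize every parameter orthogonal to $v$. By \eqref{param} and Proposition \ref{heisenberg}, these motions form the whole stabilizer of $v$ in $H_{D'}$.

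(b) Join $D$ and $D'$ by a band to form a $4$-disc $\Delta$. The element $T_\Delta\sigma_D^{-2}\sigma_{D'}^{-2}$ is a motion of $D$ around $D'$, and also a motion of $D'$ around $D$. So it lies in $N_D\cap N_{D'}$. A lift of $\partial\Delta$ has class $v\pm gv'$, where $g\in\pi$ depends on the band and is arbitrary. By the Picard--Lefschetz formula our element maps to $E(v,\pm gv',0)$. Products of such elements give all $\lambda$.
\end{proof}

\nsub
The two properties in Corollary \ref{twodiscs} force the kernel of $\rho$ to be central. We prove this over any ring $A$ as in Section \ref{heis}, because we shall need it again in Section \ref{proofreps}.

\begin{prop}\label{central}
Let $A$ and $M$ be as in Section \ref{heis}, with $M$ of Witt index at least $g_0+3$. Let $\rho:Q\to\UU(M)$ be a group homomorphism, and let $p_i=(e_i,f_i)$, $i=1,2,3$, be mutually orthogonal hyperbolic pairs. Suppose that for each of these six vectors $v$ we are given a subgroup $N_v\subset Q$ mapping isomorphically onto $\cN_v$. Suppose also that, whenever $v$ and $v'$ belong to different pairs:
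\begin{itemize}
\item[\rm (a)] every element of $N_{v'}$ which fixes $v$ normalizes $N_v$;
\item[\rm (b)] the image of $N_v\cap N_{v'}$ contains $E(v,\lambda v',0)$ for all $\lambda\in A$.
\end{itemize}
Then the group $Q_1$ generated by $N_{e_i}$ and $N_{f_i}$ does not depend on $i$, and $Q_1\cap\ker\rho$ is central in $Q_1$.
\end{prop}

\begin{proof}
A \emph{lift} $\tilde p$ of a hyperbolic pair $p=(e,f)$ consists of $p$ and of two subgroups $N_e,N_f\subset Q$ mapping isomorphically onto $\cN_e,\cN_f$. The group $Q$ acts on lifts, by conjugation on the subgroups. We are given three lifts $\tilde p_1,\tilde p_2,\tilde p_3$. Call their $Q$-translates \emph{admissible}.

Let $\tilde p$ be a lift and let $q$ be a hyperbolic pair orthogonal to $p$. For each of the two vectors $v$ of $q$, consider the subgroup of $Q$ generated by:

-- the elements of $N_e$ mapping to some $E(v,\lambda e,0)$, and their conjugates by the elements of $N_f$ which fix $v$;

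-- the elements of $N_f$ mapping to some $E(v,\lambda f,0)$.

\noindent Write $\tilde p(q)$ for $q$ together with these two subgroups. This construction is $Q$-equivariant. We claim that
\begin{equation}\label{standard}
\tilde p_i(p_j)=\tilde p_j\qquad(i\neq j).
\end{equation}
By (a) and (b), the subgroup attached to a vector $v$ of $p_j$ is contained in $N_v$. Its parameters include $Ae_i$ and $Af_i$. They also include the images of $e_i$ under the elements of $\cN_{f_i}$ fixing $v$. Modulo $Af_i$, these images are the vectors $e_i+w$ with $w\in p_i^\perp\cap v^\perp$ arbitrary. So all parameters occur, and \eqref{standard} follows from \eqref{param}. In particular $Q_1$ does not depend on $i$.

By (a), the elements of $N_{e_2}$ and $N_{f_2}$ which fix $p_1$ also fix $\tilde p_1$. They act on $p_1^\perp$ through generators of $\EU(p_1^\perp)$, which is transitive on hyperbolic pairs by Corollary \ref{transitive}. In the same way, the stabilizer of $\tilde p_1$ and $\tilde p_2$ is transitive on the hyperbolic pairs of $(p_1\oplus p_2)^\perp$. So any triple $(p_1,q,q')$ of mutually orthogonal pairs is the image of $(p_1,p_2,p_3)$ under an element fixing $\tilde p_1$. The same holds with the indices permuted.

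By equivariance and \eqref{standard} we conclude the following. If $\tilde p$ is admissible and $p,q,q'$ are mutually orthogonal, then $\tilde q=\tilde p(q)$ is an admissible lift of $q$, and
\[
\tilde q(p)=\tilde p,\qquad \tilde q(q')=\tilde p(q').
\]
In other words, the admissible lifts are the vertices of a covering space of the $2$-skeleton of $\cW(M)$, on which $Q$ acts. By Theorem \ref{stability}\,(a), the connected component $\mathcal F$ of $\tilde p_1$ contains exactly one lift of each hyperbolic pair. It contains $\tilde p_2$ and $\tilde p_3$.

The groups $N_{e_1}$ and $N_{f_1}$ are generated by elements which fix $p_2$ or $p_3$. By (a) these elements fix $\tilde p_2$ or $\tilde p_3$, so they preserve $\mathcal F$. Hence $Q_1$ preserves $\mathcal F$. An element of $Q_1\cap\ker\rho$ must then fix $\tilde p_1$, that is, normalize $N_{e_1}$ and $N_{f_1}$. It centralizes them, because $\rho$ is injective on both.
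\end{proof}

\nsub
We can now finish the proof of Proposition \ref{presentation}. Take three disjoint $3$-discs, each with a chain of two arcs. They give mutually orthogonal hyperbolic pairs $p_i=(e_i,f_i)$, and six subgroups of the form $N_D$. These lie in $G_0$. By Proposition \ref{heisenberg} and Corollary \ref{twodiscs}, Proposition \ref{central} applies to them.

It shows first that disjoint $3$-discs define the same group $Q_1$. By Lemma \ref{discs}, $Q_1$ contains $N_D$ for every $2$-disc $D$. So it contains all half twists, and $Q_1=G_0$ by Section \ref{geometry}. Using Lemma \ref{module} and Proposition \ref{K2}, we obtain a central extension
\[
1\longrightarrow Z_0\longrightarrow G_0\stackrel{\rho}{\longrightarrow}\SU(M)\longrightarrow1 .
\]
As $G_0$ is perfect, $Z_0$ is the cokernel of $H_2(G_0,\ZZ)\to H_2(\SU(M),\ZZ)$. By Proposition \ref{K2}, it is enough to find commuting lifts of $h_x$ and $h_y$ in $G_0$.

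Let $D_i$ be the $2$-disc corresponding to $e_i$, and let $g\in\pi$. A motion of $D_i$ with $\psi=(g,1)$ multiplies $e_i$ by $g$ and acts trivially on $e_i^\perp/Re_i$. So it acts as the product of $\delta_i(g)$ and an element of $\cN_{e_i}$. By Proposition \ref{heisenberg}, $\delta_i(g)$ has a unique lift $\tilde\delta_i(g)\in H_{D_i}$.

All these lifts commute. Indeed $\tilde\delta_j(h)$ normalizes $H_{D_i}$: this is clear for $j=i$, and follows from Corollary \ref{twodiscs}\,(a) for $j\neq i$. So $[\tilde\delta_i(g),\tilde\delta_j(h)]$ lies in $H_{D_i}\cap\ker\rho$, which is trivial.

The class of $\tilde\delta_i(g)$ in $H_1(C,\ZZ)$ does not depend on $i$. Hence $\tilde\delta_1(x)\tilde\delta_2(x)^{-1}$ and $\tilde\delta_1(y)\tilde\delta_3(y)^{-1}$ belong to $G_0$. They are commuting lifts of $h_x$ and $h_y$. Therefore $Z_0=1$. This proves Proposition \ref{presentation}, and with it Theorem \ref{main}. \hfill$\Box$

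\section{Proof of Theorem \ref{reps}}\label{proofreps}

\nsub
The group $\Ga=\SU(M)$ contains $\cN_{e_1}$, so it is infinite. It is residually finite because the ideals of finite index in $R$ have intersection zero. This is (a).

\nsub
Let $\tau$ be a finite-dimensional representation of $\Ga$ in characteristic different from $3$. The group $\cN_{e_1}$ has exponent dividing $9$, so its image under $\tau$ is finite by Burnside's theorem. Hence
\[
I_0=\{\lambda\in R:\ \tau(E(e_1,\lambda e_2,0))=1\}
\]
is an additive subgroup of finite index in $R$. It is an ideal, as one sees by conjugating with the elements $\delta_2(g)\delta_3(g)^{-1}$ of $\Ga$. Put $I=I_0\cap\bar I_0$, and let $\cN(I)$ be the subgroup of $\cN_{e_1}$ acting trivially on $M/IM$.

Then $\cN(I)\subset\ker\tau$. Indeed, by Corollary \ref{transitive}, $\ker\tau$ contains $E(e_1,\lambda e,0)$ for every $\lambda\in I$ and every vector $e$ of a hyperbolic pair in $p_1^\perp$. Such vectors span $p_1^\perp$, so we obtain all the parameters of $\cN(I)$. Taking commutators with $\cN_{e_1}$ gives the central elements $\lambda+\bar\lambda$ with $\lambda\in I$, which exhaust $I\cap R^+$.

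So $\tau$ factors through the quotient $Q$ of $\Ga$ by the normal closure of $\cN(I)$. This group maps to the finite group $\UU(M/IM)$. The six vectors $e_i,f_i$ lie in one $\Ga$-orbit. So the images in $Q$ of the six groups $\cN_v$ map isomorphically onto the corresponding subgroups of $\UU(M/IM)$. They generate $Q$, and they inherit conditions (a) and (b) of Proposition \ref{central} from $\Ga$. By that proposition, applied over $R/I$, the centre of $Q$ has finite index. By Schur's theorem the commutator subgroup of $Q$ is finite. As $\Ga\simeq G_0$ is perfect, $Q$ is finite. This is (b).

\nsub
Finally set $y=1$, and let $M_1$ be the resulting module over $\FF_3[x^{\pm1}]$. The groups $\cN_v$ for $M$ surject onto those for $M_1$. By Proposition \ref{K2}, $\Ga$ surjects onto $\EU(M_1)=\SU(M_1)$. This is the group of $\FF_3[x+x^{-1}]$-points of an outer form of $\SL(n)$ over the global field $\FF_3(x+x^{-1})$. The place at infinity splits in the quadratic extension $\FF_3(x)$, so the form is split there. By Harder's theorem \cite{Ha}, $\SU(M_1)$ is a lattice in $\SL(n,\FF_3(\!(t)\!))$. This is (c). \hfill$\Box$

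\end{document}
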